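\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{rem}[defi]{Remark}
\DeclareMathOperator{\divop}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\RR}{\mathbb{R}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Blow-up in singular kinetic Cucker--Smale models]{Finite-time blow-up in kinetic Cucker--Smale models with singular influence function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the kinetic Cucker--Smale equation with influence function $r^{-2\lambda}$ has smooth, compactly supported solutions that blow up in finite time, in every dimension $N\geq2$ and for every exponent $\lambda\in(0,N/2)$.
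\end{abstract}

\maketitle

\section{Introduction}

This paper gives a negative answer to the global regularity problem for the singular kinetic Cucker--Smale equation
\begin{equation}\label{CS}
\partial_tf+v\cdot\nabla_xf=\divop_v\left(\mu vf+Q_{CS}^{\phi_0}(f,f)\right),\qquad t\geq0,\ x,v\in\RR^N.
\end{equation}
The unknown $f=f(t,x,v)\geq0$ is a distribution of individuals, and $\mu\geq0$ is a friction coefficient, which may vanish. The alignment operator and the influence function are
$$Q_{CS}^{\phi}(f,f)=f(t,x,v)\int_{\RR^{2N}}\phi(x-y)(v-v')f(t,y,v')\,dy\,dv',\qquad \phi_0(x)=\frac1{|x|^{2\lambda}},\quad 0<\lambda<\frac N2.$$
The density and the current are denoted by $\rho=\int f\,dv$ and $j=\int vf\,dv$.

For smooth influence functions, such as the one proposed by Cucker and Smale \cite{CS}, smooth solutions of the kinetic model are global and their flocking behavior is well understood \cite{CFRT,HL,HT}. Global weak solutions also exist for rough bounded kernels \cite{Shv}. Singular kernels were introduced to reinforce the interaction between close neighbors \cite{HL,Pes}; see \cite{MMPZ} for a survey. Poyato and Soler \cite{PS} derived an Euler-type system with kernel $\phi_0$, for $\lambda\leq1/2$, by removing the regularization in
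$$\phi_\varepsilon(x)=(\varepsilon^2+|x|^2)^{-\lambda}$$
together with a hydrodynamic limit. They point to the lack of $L^q$ bounds on the density as a main obstacle, and their limit is taken in the space of measures.

The theory of \eqref{CS} itself shows the same division between functions and measures. Carrillo, Choi and Hauray \cite{CCH} proved well-posedness in $L^1\cap L^q$ for $2\lambda<N-1$ and $(2\lambda+1)q'<N$, but only locally in time. Local results for stronger singularities are due to Choi and Jung \cite{CJ}. Global solutions have been built as measures, by Mucha and Peszek \cite{MP} for $\lambda<1/4$, and through a first order reduction in dimension one or for a modified kernel \cite{CZ,PP}. For $2\lambda\geq N$ weak solutions are necessarily monokinetic \cite{FP}, so $(0,N/2)$ is the natural range for a kinetic description. Breakdown is known for the Euler-alignment system \cite{CT,TT}, but it comes from the crossing of trajectories, which is harmless in phase space. To our knowledge, it has remained open whether regular solutions of \eqref{CS} are global.

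Alignment dissipates energy and never enlarges the convex hull of the velocities, so one might expect them to be. Our main result says that they are not, however weak the singularity is.

\begin{theo}\label{main}
Let $N\geq2$, $\lambda\in(0,N/2)$ and $\mu\geq0$. For every $M>0$ and $T>0$ there is a nonnegative $f^0\in C_c^\infty(\RR^{2N})$ of mass $M$ such that the smooth solution of \eqref{CS} with initial datum $f^0$ has a maximal time of existence $T^*\leq T$, and
$$\limsup_{t\to T^*}\|\nabla_{x,v}f(t)\|_{L^\infty}=\infty.$$
\end{theo}

Up to the Coulomb exponent $2\lambda=N-1$, and hence in the whole range $\lambda\leq1/2$, the density itself concentrates.

\begin{theo}\label{second}
The datum in Theorem \ref{main} can be chosen so that the following also holds.
\begin{enumerate}
\item If $2\lambda\leq N-1$ and $q>N/(N-2\lambda)$, then $\|\rho(t)\|_{L^q}$ and $\|f(t)\|_{L^q}$ are unbounded on $[0,T^*)$. The global solutions $f_\varepsilon$ with influence function $\phi_\varepsilon$ and the same datum satisfy $\sup_{t\leq T}\|\rho_\varepsilon(t)\|_{L^q}\to\infty$ as $\varepsilon\to0$.
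\item If $2\lambda<N-1$, then
$$\lim_{t\to T^*}(\phi_0*\rho)(t,0)=\infty,\qquad\limsup_{t\to T^*}\,(T^*-t)(\phi_0*\rho)(t,0)=\infty.$$
\end{enumerate}
\end{theo}

In particular, the local theorem of \cite{CCH} for \eqref{CS} cannot be made global for any of its exponents $(\lambda,q)$.

Let us describe the mechanism. Near a point at rest, and for $\mu=0$, trajectories approximately obey
$$\ddot\xi+a\dot\xi=(\nabla b)\xi,\qquad a=\phi_0*\rho,\quad b=\phi_0*j.$$
The damping shrinks velocities but not distances. A steady configuration gives no restoring force, since $\divop b=-\partial_ta$. However, for $N\geq2$ the trace-free part of $\nabla b$ is unconstrained. A fast swarm passing near the point, which we call a \emph{pulse}, can exert any prescribed trace-free kick. A suitable periodic train of kicks, combined with the damping produced by a heavy cloud at rest, which we call a \emph{brake}, contracts all $2N$ directions of phase space at the same exponential rate.

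The $n$-th \emph{generation} consists of one brake and $n+1$ pulses. One pulse stops the incoming brake, and the others give the kicks. Its parameters are powers of $n$, whereas it contracts a neighborhood of the origin by $e^{-n}$. The next generation waits in that neighborhood with an exponentially small mass, and the contraction turns it into a smaller and faster copy of its predecessor. The durations have a finite sum. Since exponentials beat powers, the sum of all generations is smooth at the initial time.

Several ideas come from elsewhere. Blow-up through infinitely many layers, each amplified by the previous ones, goes back to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. See \cite{CFM} for an introduction, and \cite{Zheng} and its references for unforced constructions that end, as ours does, with a limiting datum and a comparison argument. The picture of a device that builds a faster copy of itself is Tao's \cite{Tao}. Confinement by alternating trace-free forces is the principle of the Paul trap \cite{Paul}.

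Section \ref{S2} collects basic facts on the kinetic model, and Section \ref{S3} treats the linear dynamics. The cascade is built in Section \ref{S4}, where Theorem \ref{main} is proved. Section \ref{S5} contains the proof of Theorem \ref{second}. The local theory that we use is proved in Appendix \ref{App}.

\section{Characteristics and scalings of the kinetic model}\label{S2}

We write $\alpha=2\lambda$, $z=(x,v)$ and $|z|=|x|+|v|$. Since $N\geq2$ and $0<\alpha<N$, we can fix $\beta,\gamma$ with
\begin{equation}\label{betagamma}
\max\{0,\alpha+1-N\}<\beta<\gamma<1,\qquad\beta+\gamma<\alpha.
\end{equation}
Outside Appendix \ref{App}, constants $C,c>0$ depend only on $N$ and $\alpha$, also when they appear as exponents.

\subsection{Characteristics and changes of units}
For an even influence function $\phi\geq0$, the \emph{fields} of $f$ are $a=\phi*\rho$ and $b=\phi*j$. The equation says that the measure $f(t)$ is transported by the flow $Z(t,s)=(X,V)$ of
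$$\dot X=V,\qquad\dot V=F(t,X,V),\qquad F=b-(\mu+a)v.$$
The linearized equation and the Jacobian are
\begin{equation}\label{lin}
\dot\xi=\eta,\quad\dot\eta=(\nabla b-V\otimes\nabla a)\xi-(\mu+a)\eta,\qquad\det\nabla Z(t,s)=e^{-N\int_s^t(\mu+a)}.
\end{equation}
If $f$ is even in $z$, then $a$ is even, $b$ and the flow are odd, and the origin is at rest.

Equation \eqref{CS} keeps its form if lengths, times, velocities and masses are measured in units $L$, $\Theta$, $L/\Theta$ and $L^\alpha/\Theta$. In the new units $\mu$ and $a$ are multiplied by $\Theta$, and $\nabla b$ by $\Theta^2$. Each further space derivative gives a factor $L$. In particular, if $f$ is a solution, then so is
\begin{equation}\label{scaling}
L^{\alpha-2N}f(t,x/L,v/L),
\end{equation}
which has the same lifespan and $L^\alpha$ times the mass.

\begin{pro}\label{local}
Let $0\leq f^0\in C_c^\infty(\RR^{2N})$.
\begin{enumerate}
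\item Equation \eqref{CS} has a unique maximal smooth solution on an interval $[0,T^*)$, with support bounded on bounded time intervals. If $T^*<\infty$, then $\nabla f$ is unbounded. If in addition $\alpha\leq N-1$, then $\int_0^{T^*}\|a\|_{L^\infty}\,dt=\infty$.
\item Let $f_k$ solve the equation with smooth influence functions $\phi_k\geq0$ and data $0\leq f_k^0\in C_c^\infty$ supported in a fixed ball. Assume that $\phi_k\to\phi_0$ in $L^1_{loc}$ and $f_k^0\to f^0$ uniformly. Then, for each $T'<T^*$, $f_k\to f$ uniformly on $[0,T']\times\RR^{2N}$, with supports in a fixed ball.
\end{enumerate}
\end{pro}

\subsection{Bounds for the fields}

\begin{lem}\label{fields}
Let $\phi\geq0$ be even, with $|\nabla^k\phi(x)|\leq C|x|^{-\alpha-k}$ for $k\leq2$. Let $f\geq0$ have mass at most $m$ and be supported in $\{|v|\leq U\}$, and let $r>0$.
\begin{enumerate}
\item At distance at least $r$ from the support of $\rho$, we have $|\nabla^ka|+U^{-1}|\nabla^kb|\leq Cmr^{-\alpha-k}$ for $k\leq2$.
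\item Let $f\in C_c^1$, let $[f]_\beta$ be its H\"older seminorm in $x$ (uniform in $v$), and assume $|\{v:f(x,v)>0\}|\leq\mathcal V$ for a.e.\ $x$. Then, everywhere,
$$a\leq C\left(m+\mathcal V\|f\|_\infty r^N\right)r^{-\alpha},\qquad|\nabla a|+U^{-1}|\nabla b|\leq C\left(m+\mathcal V[f]_\beta r^{N+\beta}\right)r^{-\alpha-1}.$$
\end{enumerate}
\end{lem}
\begin{proof}
The first part is immediate. For the second, note that $\rho\leq\mathcal V\|f\|_\infty$ and $[\rho]_\beta+U^{-1}[j]_\beta\leq4\mathcal V[f]_\beta$. Split the convolutions at $|x-y|=r$. In the inner part of $\nabla a$ and $\nabla b$ we may subtract $\rho(x)$ and $j(x)$, because $\nabla\phi$ is odd. The resulting integral converges since $\beta>\alpha+1-N$.
\end{proof}

We say that a diffeomorphism $\Psi$ of $\RR^{2N}$ has \emph{distortion} at most $\Pi\geq2$ on a closed set $\Sigma$ if
$$|\nabla\Psi|,\quad|(\nabla\Psi)^{-1}|,\quad\big|\nabla\log|\det\nabla\Psi|\big|\ \leq\ \Pi\qquad\text{on }\Sigma.$$
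A composition then has distortion at most $2\Pi_1\Pi_2$, and an inverse at most $\Pi^2$. If $g$ is supported in $\Sigma$, the push-forward $\Psi_\#g=(g/|\det\nabla\Psi|)\circ\Psi^{-1}$ satisfies
\begin{equation}\label{push}
\|\Psi_\#g\|_{C^{0,\beta}}\leq\Pi^C\|g\|_{C^{0,\beta}},\qquad\|\Psi_\#g\|_{C^1}\leq\Pi^C\|g\|_{C^1}.
\end{equation}
No convexity is needed here. To bound the increment of a continuous function along a segment, one can cut the segment at the zeros nearest to its ends, so only segments inside the support matter.

\section{Pulses and linear dynamics near a rest point}\label{S3}

\subsection{The kick of a pulse}
Denote by $y_\perp$ the component of $y$ orthogonal to $u$, and set
$$O=\{(y,u):\ |y|<3,\ |y_\perp|>2,\ 1<|u|<2,\ |u_1|<|u|/2\}.$$
For $(y,u)\in O$ and $s\in\RR$,
\begin{equation}\label{line}
|y+su|\geq\max\{2,|s|-3\}\geq(1+|s|)/4.
\end{equation}
For a freely streaming distribution with datum $g\in C_c^\infty(O)$, the time integral of $\nabla b(t,0)$ is
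$$\mathcal K(g)=\int_O\int_\RR u\otimes\nabla\phi_0(-y-su)\,ds\ g(y,u)\,dy\,du.$$

\begin{lem}\label{kick}
Every trace-free matrix equals $\mathcal K(g)$ for some even, nonnegative $g\in C_c^\infty(O)$.
\end{lem}
\begin{proof}
The inner integral equals $c_\alpha|y_\perp|^{-\alpha-1}|u|^{-1}u\otimes y_\perp$ with $c_\alpha>0$. It is trace-free and even in $(y,u)$, and it changes sign under $y\mapsto-y$, which preserves $O$. Hence the convex cone $\{\mathcal K(g):g\geq0\}$ is a linear space of trace-free matrices, and $g$ can be symmetrized. If a matrix $A$ is orthogonal to this space, then $u\cdot Ay=0$ whenever $|u_1|<|u|/2$ and $y\perp u$. Thus $A^{\mathsf T}$ has an open set of eigenvectors, and $A$ is a multiple of the identity.
\end{proof}

To stop the brakes we use the trace-free matrix
$$J=\begin{pmatrix}1-N/2&-1\\1&1-N/2\end{pmatrix}\oplus I_{N-2}.$$
It has no eigenvalue in $(-\infty,0]$, and therefore
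\begin{equation}\label{J}
|(I+sJ)\xi|\geq c(1+s)|\xi|\qquad\text{for all }s\geq0.
\end{equation}

\subsection{The trap}
We write the propagator from time $s$ to time $t$ of a linear system
\begin{equation}\label{ref}
\dot\xi=\eta,\qquad\dot\eta=\bar P(t)\xi-\bar a(t)\eta
\end{equation}
in blocks, as $S(t,s)=\left(\begin{smallmatrix}A&B\\A'&B'\end{smallmatrix}\right)$.

\begin{lem}\label{trap}
There is an $N$-periodic sequence $(M_i)_{i\geq1}$ of trace-free matrices with the following property. Let $\bar a,\bar P$ be continuous on an interval $[0,\tau]\subset[0,n]$, and suppose that
$$E(t)=\int_0^t\bar P-\sum_{1\leq i\leq\min\{t,n-1\}}M_i\qquad\text{satisfies}\qquad|E|\leq C,\quad\int_0^\tau\big(|\bar a-2|+|E|\big)\leq Cn^{-4}.$$
If $n$ is large, then for all $t,s\in[0,\tau]$,
$$|S(t,s)|\leq Cne^{s-t},\qquad\text{and}\qquad|B(t,s)\eta|\geq c|t-s|e^{s-t}|\eta|\quad\text{if }|t-s|\geq1/8.$$
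\end{lem}
\begin{proof}
Choose $\vartheta>0$ with $\vartheta+1/\vartheta=2+N(\cosh1-1)$. Let $\sigma$ be the continuous $N$-periodic function with $\sigma''=\sigma$ between consecutive integers, $\sigma(0)=\vartheta$ and $\sigma(1)=\dots=\sigma(N-1)=1$. It is positive. At an integer $l$ its derivative jumps by $d_l\sigma(l)$, where
$$d_l\sinh1=\frac{\sigma(l+1)+\sigma(l-1)}{\sigma(l)}-2\cosh1.$$
The choice of $\vartheta$ gives $d_1+\dots+d_N=0$. We take $M_i=\diag(d_{i+1},\dots,d_{i+N})$.

Consider first the ideal system $\ddot\xi+2\dot\xi=0$ on $[0,n]$, with $\dot\xi$ jumping by $M_i\xi$ at the times $i=1,\dots,n-1$. Its $l$-th coordinate has the solutions
$$e^{-t}\sigma(t+l),\qquad e^{-t}\sigma(t+l)\int_0^t\sigma(s+l)^{-2}\,ds.$$
So its propagator obeys $|S_0(t,s)|\leq Cne^{s-t}$. The block $B_0(t,s)$ is diagonal, with entries comparable to $(t-s)e^{s-t}$.

For a solution of \eqref{ref}, put $\tilde\eta=\eta-E\xi$. Then $\tilde\eta$ jumps by $M_i\xi$ at time $i$, and between the jumps
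$$\dot\xi=\tilde\eta+E\xi,\qquad\dot{\tilde\eta}=-(\bar a+E)(\tilde\eta+E\xi).$$
This differs from the ideal system by coefficients of size $Cn^{-4}$ in $L^1$. By Duhamel's formula and Gronwall's lemma, its propagator $\tilde S$ satisfies $|\tilde S-S_0|\leq Cn^{-2}e^{s-t}$. Since $E$ is bounded, and $S$ and $\tilde S$ have the same block $B$, both claims follow.
\end{proof}

\subsection{Perturbations concentrated near one instant}
The field of a cloud is large while it is focused. The next lemma only needs it to be small after weighting by the time to the focus.

\begin{lem}\label{focus}
Let $Q\geq2$, and let $w\geq1/2$ be a continuous function on an interval of length at most $Q$. Assume that the propagator of \eqref{ref} satisfies
\begin{equation}\label{Sb}
|A|,|A'|,|B'|\leq Q\frac{w(t)}{w(s)},\qquad|B|\leq Q|t-s|\frac{w(t)}{w(s)}.
\end{equation}
Let $(\xi,\eta)$ solve \eqref{ref} with coefficients $\bar P+\tilde P$ and $\bar a+\tilde a$, and take the value $(\xi_0,\eta_0)$ at time $t_0$. Suppose that
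$$\int\big(|\tilde a|+|t-t_0||\tilde P|\big)\,dt\leq\kappa\leq\frac1{4Q},\qquad1+\int|\tilde P|\,dt\leq\Lambda.$$
Then, with $(\bar\xi,\bar\eta)=S(t,t_0)(\xi_0,\eta_0)$, and for $s$ between $t_0$ and $t$,
\begin{align}
|t-t_0|^{-1}|\xi(t)-\bar\xi(t)|+|\eta(t)-\bar\eta(t)|&\leq CQ^2w(t)\big(\Lambda|\xi_0|+\kappa|\eta_0|\big),\label{fa}\\
|\xi(s)|+\Lambda^{-1}|\eta(s)|&\leq CQ^3\frac{w(s)}{w(t)}\big(|\xi(t)|+|\eta(t)|\big).\label{fb}
\end{align}
\end{lem}
\begin{proof}
All integrals and suprema are taken between $t_0$ and $t$. Let $\mathcal I=\int w^{-1}|\tilde P\xi-\tilde a\eta|$. Duhamel's formula from $t_0$ gives
$$|\xi-\bar\xi|(s)\leq Qw(s)|s-t_0|\mathcal I,\qquad|\eta-\bar\eta|(s)\leq Qw(s)\mathcal I.$$
Inserting this and \eqref{Sb} in the definition of $\mathcal I$ yields $\mathcal I\leq2Q(\Lambda|\xi_0|+\kappa|\eta_0|)+Q\kappa\mathcal I$, which proves \eqref{fa}.

Next use Duhamel's formula from $t$. If $s'$ lies between $s$ and $t$, then both $|s-s'|$ and $|s-t_0|$ are at most $|s'-t_0|$. Put
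$$Y_0=\frac{|\xi(t)|+|\eta(t)|}{w(t)},\qquad Y=\sup_s\frac{|\xi|+|s-t_0||\eta|}w,\qquad Y'=\sup_s\frac{|\eta|}w.$$
We obtain $Y\leq2Q^2Y_0+2Q\kappa Y$ and $Y'\leq QY_0+Q\Lambda Y+Q\kappa Y'$. This proves \eqref{fb}.
\end{proof}

\section{The cascade of generations}\label{S4}

Each pulse has to be aimed at the origin at its own time, while all the other clouds deflect it. We therefore prescribe each cloud at a different time, and solve the resulting problem by a fixed point argument. We do this for finitely many generations and a truncated kernel, with bounds that do not depend on the truncation.

\subsection{Hierarchy of scales and admissible families}

We choose first a large $p$, depending on $N$ and $\alpha$, and then a large integer $n_0$. No constant $C$ depends on these choices. Generation $n\geq n_0$ has the parameters
$$Q=n^3,\quad R=n^p,\quad\Gamma=R^p,\quad H=\Gamma^p,\quad W=H^p,\quad D=W^p,\quad\Delta=W^{-1/2}.$$
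Thus each of $R,\Gamma,H,W,D$ dominates any fixed power of the preceding parameters. We add a subscript $n$ when several generations are involved.

Take $L_{n_0}=1$, and $\Theta_{n_0}>0$ so small that $\mu\Theta_{n_0}\leq2n_0^{-2}$ and $(n_0+2)\Theta_{n_0}\leq T$. Define
$$\Theta_n=\frac{\Theta_{n-1}}{n^2},\quad L_n=\frac{e^{-n}L_{n-1}}{D_n},\qquad T_{n_0-1}=0,\quad T_{n_0}=\Theta_{n_0},\quad T_{n+1}=T_n+\left(n+\tfrac12\right)\Theta_n.$$
The times $T_n$ increase to a limit $T_\infty\leq T_n+(n+1)\Theta_n$, so $T_\infty\leq T$. Put $\nu_{n_0}=\mu\Theta_{n_0}$ and $\nu_n=2n^{-2}$ for $n>n_0$. Then
\begin{equation}\label{tele}
\mu+\sum_{k=n_0}^n\frac{2-\nu_k}{\Theta_k}=\frac2{\Theta_n}.
\end{equation}

By \emph{units $n$} we mean the units $L_n,\Theta_n$, with the origin of time at $T_n$. In these units $[T_{n-1},T_\infty]$ becomes an interval $I_n$ of length at most $Q$. It starts at $-n^2(n-\frac12)$, or at $-1$ if $n=n_0$, and it ends between $n+\frac12$ and $n+1$. On $I_n$ we set
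$$w(t)=e^{-t/n^2},\qquad\mathcal Z_n(t)=\{|z|\leq W^2w(t)\}.$$
We have $w\geq1/2$, and $w\leq2$ for $t\geq-1$. By the choice of $L_n$,
\begin{equation}\label{nest}
\mathcal Z_n(t)\subset\{|z|\leq1/10\}\quad\text{in units }k,\qquad\text{for all }k<n,\ t\in I_n.
\end{equation}

Generation $n$ has $n+2$ clouds. A cloud $c$ comes with a time $t_c$, a mass factor $m_c$, a linear map $\Xi_c$, a set of labels $\Sigma_c$ and an even profile $0\leq g_c\in C_c^\infty$ supported in the interior of $\Sigma_c$. The aim is that it be close to $m_c(\Xi_c)_\#g_c$ at time $t_c$. In units $n$ the choices are as follows.
\begin{itemize}
\item \emph{Pulses $i=1,\dots,n$.} Here $t_i=i$, $h_i=m_i=1$ and $\mathcal K(g_i)=M_i$.
\item \emph{Pulse $0$.} Here $t_0=-\Delta$, $h_0=H$, $m_0=\Gamma H^\alpha$ and $\mathcal K(g_0)=J$. We put $M_0=\Gamma J$.
\item \emph{The brake $*$.} Here $t_*=0$, $m_*=(2-\nu_n)R^\alpha$, $\Xi_*(y,u)=(Ry,u)$ and $\int\phi_0(y)g_*=1$. The set $\Sigma_*$ is the union of the two sets $\{|y\pm e_1|\leq1/16,\ |u|\leq1\}$.
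\end{itemize}
For every pulse, $\Xi_i(y,u)=(h_iy,Wu)$, and $\Sigma_i\subset O$ is a finite union of products of two closed balls. The profiles exist by Lemma \ref{kick}. By periodicity we need only finitely many profiles and label sets, and we fix them once for all generations.

The \emph{window} of pulse $i$ is the interval $|t-t_i|\leq\Delta$. We also define
$$\ell_i(t)=h_i+W|t-t_i|,\qquad\ell_*(t)=1+\Gamma|t|,$$
and, for $t\geq0$,
$$U(t)=1+\int_0^t\Big(n^{-9}R+n\sum_{i=0}^nm_iWR(R+\ell_i)^{-\alpha-1}\Big)ds.$$
We shall often use the elementary bounds
\begin{equation}\label{ints}
\int_{I_n}\ell_i^{-\gamma}\leq CQW^{-\gamma},\qquad\int_{I_n}W\ell_i^{-1-\gamma}\leq C,\qquad\int_{|t-t_i|\geq\Delta}W\ell_i^{-1-\gamma}\leq CW^{-\gamma/2},
\end{equation}
and the first two with $\ell_*,\Gamma$ in place of $\ell_i,W$. Since $t\geq0$ lies outside the window of pulse $0$,
\begin{equation}\label{U}
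U\leq1+(n+1)n^{-9}R+Cn^2R^{1-\alpha}+H^CW^{-\alpha/2}\leq2n^{-8}R.
\end{equation}

Fix a last generation $K\geq n_0$. Let $\phi=\phi^K$ be $\phi_0$ times a smooth radial cutoff at scale $L_K/10$, which vanishes near $0$ and equals $1$ for $|x|\geq L_K/10$. In all units $n\leq K$, Lemma \ref{fields} applies with uniform constants, and $\phi=\phi_0$ on $\{|x|\geq1/10\}$.

\begin{defi}\label{adm}
Let $c$ be a cloud of generation $n\leq K$. Let $f_c$ be a weakly continuous curve of even nonnegative measures on the time interval $[0,T_\infty]$, with mass $m_c\int g_c$ in units $n$ and with fields $a_c,b_c$. It is \emph{admissible} if it satisfies the conditions below that concern it. All but {\rm(D)} are written in units $n$, for $t\in I_n$.
\begin{enumerate}
\item[(P1)] On the support of pulse $i$, $|x|\leq Q^2w\ell_i$ and $|v|\leq Q^2wW$. For $t\geq-1$, also
$$|x|\geq\ell_i/5,\qquad|v|\leq3W,\qquad|x\pm Re_1|\geq R/4.$$
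\item[(P2)] $\ell_i^{-1}a_i+w|\nabla a_i|+W^{-1}|\nabla b_i|\leq H^{N+1}\ell_i^{-1-\gamma}$ for all $x$.
\item[(P3)] $\big|\int_{|t-t_i|\leq\Delta}\nabla b_i(t,0)\,dt-M_i\big|\leq1/H$.
\item[(B1)] For $t\leq0$, the brake is supported in $\{|x|\leq R^2w\ell_*,\ |v|\leq R^2w\Gamma\}$, and for all $x$
$$\ell_*^{-1}a_*+w|\nabla a_*|+\Gamma^{-1}|\nabla b_*|\leq R^3\Gamma^\beta\ell_*^{-1-\gamma}.$$
\item[(B2)] For $t\geq0$, the brake is supported in the two sets $\{|x\pm Re_1|\leq R/8,\ |v|\leq U(t)\}$, and
$$|a_*(t,0)-(2-\nu_n)|\leq n^{-6}.$$
If $\alpha<N-1$, then also $\rho_*\leq nR^{\alpha-N}$.
\item[(D)] For $n_0\leq k<n$, in units $k$ and for $t\in I_k$, the following holds. If $t\geq0$, then $f_c$ is supported in $\{|z|\leq1/10\}$. If $t\leq0$, then $f_c$ is supported in $\mathcal Z_k(t)$, and for all $x$
$$a_c+w_k|\nabla a_c|+|\nabla b_c|\leq e^{-\alpha n/2}.$$
\end{enumerate}
\end{defi}

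These conditions are convex and closed under weak convergence. In units $k\leq n$, a cloud of generation $n$ has mass at most
\begin{equation}\label{mass}
H_n^C\prod_{l=k+1}^nl^2e^{-\alpha l}.
\end{equation}
In particular, all the generations after the $k$-th have total mass at most $1$ in units $k$.

Given a family $(f_c)$, let $a,b$ be the fields of $\sum_cf_c$, and let $Z$ be their flow, which is smooth in $z$. Put
$$\Psi_c(t)=Z(t,t_c)\circ\Xi_c,$$
and let $\Psi_c^0$ be this map at the initial time, with values written in units $n_0$. Let $\chi_\delta$ be a standard even mollifier on $\RR^{2N}$. For $c$ in generation $n$ we define a new cloud by
\begin{equation}\label{map}
\tilde f_c(t)=m_c\Psi_c(t)_\#\tilde g_c,\qquad(\Psi_c^0)_\#\tilde g_c=\chi_{\delta_n}*(\Psi_c^0)_\#g_c,\qquad\delta_n=\prod_{l=n_0}^nD_l^{-p}.
\end{equation}
In words, we transport the desired shape back to the initial time, mollify it there, and transport it forward again. The mollification spares us all higher order estimates of the flow.

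\subsection{A priori bounds}

We order the clouds by generation, with the pulses of each generation before its brake.

\begin{pro}\label{inv}
Assume that all the clouds preceding $c$ are admissible, and that each of the remaining ones is admissible or zero. Then $\tilde f_c$ is admissible.
\end{pro}

The proof takes six steps. We let $n$ be the generation of $c$, and work in units $n$ unless otherwise stated. The first and third steps also apply to every earlier generation.

\subsubsection*{First step: The background}
Let $a_<,b_<$ be the fields of the generations $k<n$. Set $\bar a=\mu+a_<(t,0)$ and $\bar P=\nabla b_<(t,0)$, and let $S$ be the propagator of \eqref{ref}. We claim that, on $I_n$:
\begin{enumerate}
\item[(R1)] The bounds \eqref{Sb} hold.
\item[(R2)] $|B(t,s)\eta|\geq c|t-s|w(t)|\eta|$ for $s\geq-1$.
\item[(R3)] For $t\geq-1$, $0\leq\bar a\leq3n^{-2}$ and $|\bar P|\leq Cn^{-10}$. Hence, for $t,s\geq-1$,
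$$|A-I|+|A'|+|B'-I|\leq Cn^{-2}|t-s|,\qquad|B-(t-s)I|\leq Cn^{-2}|t-s|^2.$$
\item[(R4)] $w(|\nabla a_<|+|\nabla^2b_<|)\leq W^{-10}$ for $|x|\leq W^2w$.
\end{enumerate}
This is clear for $n=n_0$, where $\bar a=\nu_{n_0}$ and $\bar P=0$. Let $n>n_0$.

Consider a generation $k<n$ in its own units, for $t\geq0$. By (P1), (B2), \eqref{U} and Lemma \ref{fields}(1),
\begin{equation}\label{origin}
a_i(t,0)\leq Cm_i\ell_i^{-\alpha},\qquad|\nabla b_i(t,0)|\leq Cm_iW_k\ell_i^{-\alpha-1},\qquad|\nabla b_*(t,0)|\leq Ck^{-8}.
\end{equation}
For $t\geq k+\frac14$ all its pulses have $\ell_i\geq W_k/4$. From then on, the fields of the whole generation satisfy $|a-(2-\nu_k)|+|\nabla b|\leq2k^{-6}$ at the origin.

Now pass to units $n-1$. The errors of generation $k$ are multiplied by at most $\Theta_{n-1}/\Theta_k$, and $\sum_{k<n}k^{-6}\Theta_{n-1}/\Theta_k\leq Cn^{-6}$. By \eqref{tele}, for $t\geq0$,
$$\bar a=2+O(n^{-6})+\sum_ia_i(t,0),\qquad\bar P=O(n^{-6})+\sum_i\nabla b_i(t,0),$$
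where the sums run over the pulses of generation $n-1$. In particular,
\begin{equation}\label{late}
|\bar a-2|+|\bar P|\leq Cn^{-6}\qquad\text{for }t\geq(n-1)+\tfrac14.
\end{equation}
By \eqref{origin}, \eqref{ints} and (P3), we have $\int|\bar a-2|\leq Cn^{-5}$, and the function $E$ of Lemma \ref{trap} is $O(1)$ inside the windows and $O(n^{-5})$ outside. So that lemma applies.

It gives $|S|\leq Cne^{s-t}$. Hence $|B|\leq Cn|t-s|e^{s-t}$, by integrating $B'$ when $|t-s|\leq1$. It also gives the lower bound on $B$ when $|t-s|\geq1/8$. If $|t-s|\leq1/8$ and $s\geq n-\frac12-n^{-2}$, the same lower bound follows from \eqref{late}.

On passing to units $n$, the quantities $A$, $B'$ and $B/(t-s)$ are unchanged, $A'$ is divided by $n^2$, and $e^{s-t}$ becomes $w(t)/w(s)$. This proves (R1) and (R2), and \eqref{late} gives (R3).

Finally, in units $k$ and for $t\geq0$, generation $k$ is supported in $\{|x|\geq1/5\}$. Its fields therefore obey $|\nabla a|+|\nabla^2b|\leq W_k^C$ on $\{|x|\leq1/10\}$. In units $n$ this bound is multiplied by at most $L_n/L_k\leq2^{k-n+1}e^{-n}/D$. Since $w\leq e^n$, (R4) follows from \eqref{nest}.

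\medskip
Along a trajectory we shall write \eqref{lin} as a perturbation of \eqref{ref}, with
$$\tilde a=\mu+a-\bar a,\qquad\tilde P=\nabla b-V\otimes\nabla a-\bar P.$$
Inside $\mathcal Z_n$, by (R4), the earlier generations contribute at most $CW^{-8}$ to $|\tilde a|+|\tilde P|+w|\nabla a|$, and at most $CW^{-6}w$ to $|F-\bar PX+\bar aV|$. For $t\leq0$ the same is true of the later generations, by (D) and the oddness of their field $b$. We call these contributions \emph{negligible}.

The next two steps establish three properties of $\Psi=\Psi_c(t)=(X,V)$ on $\Sigma_c$, for suitable $r$ and $\theta\geq1$.
\begin{enumerate}
\item[(F1)] The map $\Psi/w(t)$ has distortion at most $W^C$. The determinant of $\nabla\Psi$ is within a factor $2$ of a number $\mathcal J(t)$ that does not depend on the labels.
\item[(F2)] On $\Psi(\Sigma_c)$, the $x$-derivatives of $\Psi^{-1}$ and of $(\log\det\nabla\Psi)\circ\Psi^{-1}$ are at most $\theta/r$.
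\item[(F3)] The image under $X$ of Lebesgue measure on $\Sigma_c$ has density at most $Cr^{-N}$.
\end{enumerate}
For (F3) it suffices that one of $\partial_yX$, $\partial_uX$ be within $Cr/n$ of a matrix $\mathcal M$ that is independent of the labels and satisfies $|\mathcal M\xi|\geq cr|\xi|$. Indeed, on each product of balls in $\Sigma_c$, the map $X$ then expands distances in that variable by a factor at least $cr/2$.

\subsubsection*{Second step: Trajectories of a pulse}
Consider a trajectory with $(X,V)(t_i)=(x,v)\in\Xi_i(\Sigma_i)$. Put $s=t-t_i$ and $(\bar X,\bar V)=S(t,t_i)(x,v)$. We claim that, on $I_n$,
\begin{equation}\label{boot}
|X-\bar X|\leq H^{-2}wW|s|,\qquad|V-\bar V|\leq H^{-2}wW.
\end{equation}
This holds near $t_i$. We work on the largest interval around $t_i$ where it holds, and improve it there.

We first show that \eqref{boot} implies the inequalities in (P1), together with $|X|\geq cw\ell_i$. The first two inequalities follow from (R1), and they keep the trajectory in $\mathcal Z_n$. For $t\leq-1$, (R1) and (R2) give
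$$|\bar X|\geq cwW|s|-CQwH,$$
and so $|X|\geq cw\ell_i$. For $t\geq-1$, (R3) gives
$$X=x+sv+O(\ell_i/n),\qquad V=v+O(W/n).$$
Hence $|X|\geq\ell_i/5$ by \eqref{line}, and $|V|\leq3W$. For $i=0$ this already gives $|X\pm Re_1|\geq R/4$. For $i\geq1$, suppose $|X\pm Re_1|<R/4$ for one of the signs. Then $|X_1|>0.9|X|$ and $\ell_i\geq cR$, so that $X=sv+O(\ell_i/n)$. This contradicts $|v_1|<|v|/2$.

Now define, along the trajectory,
$$\mathcal A=\sum_{c'}a_{c'},\qquad\mathcal E=\sum_{c'}\big(w|\nabla a_{c'}|+W^{-1}|\nabla b_{c'}|\big).$$
The sums run over generation $n$ and, for $t\geq0$, also over the later generations. We claim that
\begin{equation}\label{fast}
\int\big(\mathcal A+\mathcal E+W|s|\mathcal E\big)\,dt\leq H^CW^{-\gamma/2},\qquad\int W\mathcal E\,dt\leq H^C.
\end{equation}
There are three kinds of contribution.
\begin{itemize}
\item \emph{Pulse $i$ itself.} Use (P2), \eqref{ints} and $W|s|\leq\ell_i$.
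\item \emph{A pulse $l\neq i$.} Its part of $\int\mathcal A$ is bounded by (P2) and \eqref{ints}. Outside its window, the same two facts bound its part of $\int W\mathcal E$ by $H^CW^{-\gamma/2}$. Inside its window, it lies in $\{|x|\leq CQ^2W^{1/2}\}$, while $|X|\geq W/10$. There Lemma \ref{fields}(1) bounds its part of $W\mathcal E$ by $H^CW^{-\alpha}$. The factor $|s|\leq Q$ is harmless.
\item \emph{The brake and the later generations.} Their supports are at distance at least $cw\ell_i$ from $X$. For $t\leq0$ this follows from (B1), because $R^2\ell_*\leq\ell_i/n$. For $t\geq0$ it follows from (B2), (D) and the bounds $|X|\geq\ell_i/5$, $|X\pm Re_1|\geq R/4$. By Lemma \ref{fields}(1), their fields at $X$ satisfy (P2) with $H^C$ in place of $H^{N+1}$. So they are estimated like pulse $i$.
\end{itemize}

All these clouds have velocities at most $Q^2wW$. Up to negligible terms, we therefore have
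$$|F-\bar PX+\bar aV|\leq2Q^2wW\mathcal A,\qquad|\tilde a|\leq\mathcal A,\qquad|\tilde P|\leq Q^2W\mathcal E.$$
Duhamel's formula, (R1) and \eqref{fast} give \eqref{boot} with $H^CW^{-\gamma/2}$ in place of $H^{-2}$. This proves \eqref{boot} on $I_n$.

Moreover, Lemma \ref{focus} applies at time $t_i$ with $\kappa=1/H$ and $\Lambda=H^C$, and $\int w|\nabla a|\leq1$. From \eqref{fa}, \eqref{fb} and the Jacobian formula in \eqref{lin}, we get (F1) and (F2) with
\begin{equation}\label{rp}
r=w\ell_i,\qquad\theta=CQ^3\ell_i.
\end{equation}
For (F2), note that the velocity label is $u=v/W$ and that $\Lambda\leq W$. Note also that the variation of $\log\det\nabla\Psi$ is at most $N\int|\nabla a||\xi|$.

It remains to check (F3). If $W|s|\leq h_i$, then \eqref{fa} and (R3) give $\partial_yX=h_i(I+O(1/n))$. If $W|s|\geq h_i$, then \eqref{fa} gives
$$\partial_uX=W\big(B(t,t_i)+O(Q^2\kappa w|s|)\big),$$
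and we use (R2).

\subsubsection*{Third step: Slow trajectories before time zero}
Here pulse $0$ of generation $n$ is assumed admissible. The convex set
$$\mathcal S_n=\{|x|\leq2R,\ |v|\leq1\}$$
contains both $\Xi_*(\Sigma_*)$ and the ball $\{|z|\leq1/10\}$. We claim that every trajectory which is in $\mathcal S_n$ at time $0$ satisfies, for $t\in I_n$ with $t\leq0$,
\begin{equation}\label{slow}
|X|\leq R^2w\ell_*,\qquad|V|\leq R^2w\Gamma.
\end{equation}
We work on the largest interval ending at $0$ where this holds for all of them. On that interval they stay in $\mathcal Z_n$.

Put $P'=\tilde P-\mathbf 1_{[-2\Delta,0]}\nabla b_0(t,0)$. Then
\begin{equation}\label{slowint}
\int_{-2\Delta}^0|\nabla b_0(t,0)|\leq C\Gamma,\qquad\int|P'|\leq\frac\Gamma{R^2},\qquad\int\big(|\tilde a|+w|\nabla a|+|t||P'|\big)\leq\frac1{R^2}.
\end{equation}
Indeed, by (B1) and \eqref{ints}, the brake contributes at most $CR^5\Gamma^\beta$ to the second integral and $CQR^5\Gamma^{\beta-\gamma}$ to the third. This is enough because $\beta<\gamma<1$. By (P2) and \eqref{ints}, the pulses contribute at most $H^CW^{-\gamma/2}$, except for the term $\nabla b_0$ inside its window. In that window $|X|\leq4R^2\leq H/10$, so (P1) and Lemma \ref{fields}(1) give
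$$|\nabla b_0(t,0)|\leq C\Gamma H^\alpha W\ell_0^{-\alpha-1},\qquad|\nabla b_0(t,X)-\nabla b_0(t,0)|\leq CR^2\Gamma H^\alpha W\ell_0^{-\alpha-2}.$$
The integrals of these terms are at most $C\Gamma$ and $CR^2\Gamma/H\leq1$, and $|t|\leq2\Delta$ there. This proves \eqref{slowint}.

Thus Lemma \ref{focus} applies at time $0$ with $\kappa=2R^{-2}$ and $\Lambda=C\Gamma$. It gives
\begin{equation}\label{slowD}
|\xi|\leq CQ^2w\ell_*\big(|\xi_0|+|\eta_0|\big),\qquad|\eta|\leq CQ^2w\Gamma\big(|\xi_0|+|\eta_0|\big).
\end{equation}
The origin is at rest, so integration along a segment in $\mathcal S_n$ gives \eqref{slow} with $CQ^2R$ in place of $R^2$. This proves \eqref{slow}. As in the second step, we also find that
\begin{equation}\label{slowdist}
Z(t,0)/w(t)\ \text{ has distortion at most }W^C\text{ on }\mathcal S_n,
\end{equation}
and that $\Psi_*(t)$ satisfies (F1) and (F2) with
\begin{equation}\label{rb}
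r=Rw\ell_*,\qquad\theta=CQ^3R\Gamma\ell_*.
\end{equation}

To prove (F3), take $|\xi_0|=1$ and $\eta_0=0$, and let $t'=-2\Delta$. On $[t',0]$ we have $\xi=\xi_0+O(Q^2\Gamma\Delta)$ by \eqref{slowD}, so $\mathcal M=RI$ works there. Integrating the equation for $\eta$ over this window, and using (P3), \eqref{slowint} and \eqref{slowD}, we obtain
$$\eta(t')=-\Gamma J\xi_0+O(Q^2\Gamma/R^2).$$
For $t\leq t'$ we apply Lemma \ref{focus} at time $t'$, now with $\kappa=R^{-2}$ and $\Lambda=2\Gamma/R^2$. This gives
$$\xi(t)=\big(A(t,t')-\Gamma B(t,t')J\big)\xi_0+O(Q^4R^{-2}w\ell_*).$$
For $t\geq-1$, the matrix in parentheses is $I+\Gamma|t-t'|J+O(\ell_*/n)$ by (R3). It expands all vectors by at least $cw\ell_*$, by \eqref{J}. For $t\leq-1$ the same expansion follows from (R1), (R2) and the invertibility of $J$. Since $\partial_yX=R\,\partial_xX$, (F3) follows.

\subsubsection*{Fourth step: The brake after time zero}
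Consider a trajectory starting from $(Ry,u)\in\Xi_*(\Sigma_*)$, as long as $X$ stays in one of the balls $\{|x\pm Re_1|\leq R/8\}$. We first check that $|b-b_*|\leq\dot U$ on these balls.

The earlier generations contribute at most $Cn^{-10}R$, by (R3), (R4) and $b_<(t,0)=0$. The later ones contribute at most $1$, by (D). For a pulse,
$$|b_i|\leq Cm_iWR(R+\ell_i)^{-\alpha-1}.$$
If $\ell_i\leq20R$, this follows from Lemma \ref{fields}(1) with $r=R/8$. If $\ell_i\geq20R$, it follows from $b_i(t,0)=0$ and the same lemma, applied to $\nabla b_i$ on $\{|x|\leq2R\}$ with $r=\ell_i/10$.

By (B2) we have $|b_*|\leq Ua_*$. Therefore
$$\frac d{dt}\big(|V|-U\big)\leq-a_*\big(|V|-U\big),$$
and $|V|\leq U$. By \eqref{U}, the trajectory never reaches the boundary of its ball, and for all $t\geq0$ in $I_n$,
\begin{equation}\label{rest}
|V|\leq U(t),\qquad|X-Ry|\leq3n^{-7}R.
\end{equation}

Suppose now that $\alpha<N-1$. The density bound in (B2) gives $|\nabla b_*|+U|\nabla a_*|\leq CnU/R\leq Cn^{-7}$. Along the trajectory, pulse $i$ contributes at most $Cm_iW(R+\ell_i)^{-\alpha-1}$ to $|\nabla_xF|$. The other generations contribute at most $Cn^{-10}$. So $\int|\nabla_xF|\,dt\leq Cn^{-6}$. Since $\mu+a\geq0$, \eqref{lin} yields $\partial_yX=R(I+O(n^{-5}))$. Hence (F3) holds with $r=R$.

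\subsubsection*{Fifth step: Early history and mollification}
The trajectories labelled by $\Sigma_c$ stay in $\mathcal Z_n$ throughout $[T_{n-1},T_\infty]$. If $n>n_0$, then by \eqref{nest} they are in $\mathcal S_{n-1}$ at time $T_{n-1}$. The third step for generation $n-1$ keeps them in $\mathcal Z_{n-1}$ during $[T_{n-2},T_{n-1}]$, and so on down to the initial time. With \eqref{nest}, this gives the support conditions in (D) for these trajectories.

At time $T_{l-1}$, multiplication by $w_l=e^{l-1/2}$ followed by the change from units $l$ to units $l-1$ is the linear map
$$(x,v)\mapsto e^{-1/2}D_l^{-1}(x,l^2v).$$
Composing these maps with those in (F1) and \eqref{slowdist}, we find the following. For $k<n$, during $[T_{k-1},T_k]$ and in units $k$,
\begin{equation}\label{hist}
\Psi_c(t)/w_k(t)\ \text{ has distortion at most }\prod_{l=k+1}^nD_l^C\text{ on }\Sigma_c.
\end{equation}
Likewise, $\Psi_c^0$ has distortion at most $\Pi=\prod_{l=n_0}^nD_l^C$ on $\Sigma_c$.

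Hence $(\Psi_c^0)_\#g_c$ has $C^1$ norm at most $\Pi^C$, and its support is at distance at least $c/\Pi$ from the complement of $\Psi_c^0(\Sigma_c)$. Mollification at scale $\delta_n$ keeps the support inside $\Psi_c^0(\Sigma_c)$, and changes the function by at most $\Pi^C\delta_n^{1-\beta}$ in $C^{0,\beta}$. We apply \eqref{push} to the inverse of $\Psi_c^0$. Since $p$ is large,
\begin{equation}\label{moll}
\operatorname{supp}\tilde g_c\subset\Sigma_c,\qquad\|\tilde g_c-g_c\|_{C^{0,\beta}}\leq\Pi^C\delta_n^{1-\beta}\leq1/D.
\end{equation}
Also, $\tilde g_c$ is smooth, even and nonnegative, and has the same integral as $g_c$.

\subsubsection*{Sixth step: Admissibility}
All the support conditions follow from \eqref{moll} and the bounds on trajectories. It remains to estimate the fields of $\tilde f_c$, which we denote in this step by $a_c,b_c$.

\emph{Conditions {\rm(P2)} and {\rm(B1)}.} We have $\tilde f_c=m_c(\tilde g_c/\det\nabla\Psi)\circ\Psi^{-1}$. By (F1), (F2) and \eqref{moll},
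$$\|\tilde f_c\|_\infty\leq Cm_c/\mathcal J,\qquad[\tilde f_c]_\beta\leq C(m_c/\mathcal J)(\theta/r)^\beta.$$
By (F1) and (F3), almost every velocity section of $\Psi(\Sigma_c)$ has measure at most $\mathcal V=C\mathcal Jr^{-N}$. Let $U_c$ be the bound on the velocities, which is $Q^2wW$ for a pulse and $R^2w\Gamma$ for the brake. Lemma \ref{fields}(2) gives
$$a_c\leq Cm_cr^{-\alpha},\qquad|\nabla a_c|+U_c^{-1}|\nabla b_c|\leq Cm_c\theta^\beta r^{-\alpha-1}.$$
Recall that $\gamma<\alpha-\beta$. With \eqref{rp}, we get (P2) with the constant $CQ^5\Gamma H^\alpha\leq H^{N+1}$. With \eqref{rb}, we get (B1) with the constant $CQ^3R^2\Gamma^\beta\leq R^3\Gamma^\beta$.

\emph{Condition {\rm(P3)}.} We have $\nabla b_i(t,0)=m_i\int V\otimes\nabla\phi_0(-X)\,\tilde g_i\,dy\,du$. In the window, \eqref{boot} and (R3) give
$$X=h_iy+sWu+O(H^{-2}\ell_i),\qquad V=Wu+O(H^{-2}W).$$
Replacing $(X,V)$ by the free motion changes the time integral by at most
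$$CH^{-2}m_i\int W\ell_i^{-\alpha-1}\,dt\leq C\Gamma H^{-2}.$$
Replacing $\tilde g_i$ by $g_i$ costs at most $C\Gamma/D$, and extending the time integral to $\RR$ costs at most $H^CW^{-\alpha/2}$. What remains is $m_ih_i^{-\alpha}\mathcal K(g_i)=M_i$.

\emph{Condition {\rm(B2)}.} By \eqref{rest} and \eqref{moll},
$$a_*(t,0)=m_*\int\phi_0(X)\tilde g_*\,dy\,du=2-\nu_n+O(n^{-7}).$$
For $\alpha<N-1$, the fourth step gives $\rho_*\leq Cm_*R^{-N}\leq nR^{\alpha-N}$.

\emph{Condition {\rm(D)}.} In units $k$ and for $t\leq0$, \eqref{hist} and \eqref{push} allow us to write
$$\tilde f_c(t,z)=m\,w_k^{-2N}h(z/w_k).$$
Here $m$ is bounded by \eqref{mass}, and $h$ is supported in $\{|z|\leq W_k^2\}$, with $\|h\|_{C^{0,\beta}}\leq\prod_{l=k+1}^nD_l^C$. Lemma \ref{fields}(2) with $r=w_k$ gives
$$a_c+w_k|\nabla a_c|+|\nabla b_c|\leq\prod_{l=k+1}^nD_l^Ce^{-\alpha l}\leq e^{-\alpha n/2},$$
because $D_l$ is a fixed power of $l$ and $n_0$ is large. This completes the proof of Proposition \ref{inv}.\qed

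\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $K$, and let $\mathcal C$ be the set of families in which every cloud is admissible. It is not empty: start from the zero family, and replace the clouds one at a time, in order, by $\tilde f_c$. Proposition \ref{inv} applies at each replacement. It also shows that $(f_c)\mapsto(\tilde f_c)$ maps $\mathcal C$ into itself.

Admissible clouds have fixed masses, and their supports lie in a ball that does not depend on $K$. On such measures, weak convergence is the same as convergence in $H^{-N-1}(\RR^{2N})$, and they form a compact set. Thus $\mathcal C$ is a closed convex subset of a finite product of copies of $C([0,T_\infty];H^{-N-1})$.

Since $\phi^K$ is smooth, the fields and the flow depend continuously on the family, together with their derivatives in $z$. So the map \eqref{map} is continuous. The force is bounded on the supports by a constant depending on $K$, so the curves $\tilde f_c$ are equicontinuous. The Arzel\`a--Ascoli and Schauder theorems provide a fixed point.

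Let $f_K$ be the sum of its clouds. It is transported by its own flow, so it is the smooth solution of the equation with influence function $\phi^K$ and datum $f_K^0=f_K(0)$. By (B2), in the original units,
\begin{equation}\label{big}
(\phi^K*\rho_K)(t,0)\geq1/\Theta_n\qquad\text{for }T_n\leq t\leq T_\infty,\quad n_0\leq n\leq K.
\end{equation}

By \eqref{map} and \eqref{mass}, the part of $f_K^0$ that belongs to generation $n$ has $C^k$ norm at most a constant times
$$(n+2)\,\delta_n^{-2N-k}H_n^C\prod_{l=n_0+1}^nl^2e^{-\alpha l},$$
where the constant does not depend on $n$ or $K$. For each fixed $k$ this is $\exp(-\alpha n^2/2+O(n\log n))$, which is summable in $n$. Hence $f_K^0$ is bounded in every $C^k$. A subsequence converges in every $C^k$ to some nonnegative $f^0\in C_c^\infty$. The limit is not zero, since the first generation has a fixed positive mass.

Let $T^*$ be the lifespan of the solution of \eqref{CS} with datum $f^0$, and suppose that $T^*>T_\infty$. By Proposition \ref{local}(2), along the subsequence the functions $f_K$ are eventually bounded on $[0,T_\infty]$, uniformly in $K$ and with supports in a fixed ball. Then $\phi^K*\rho_K$ is uniformly bounded as well. This contradicts \eqref{big} with $n=K$, because $\Theta_K\to0$.

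Therefore $T^*\leq T_\infty\leq T$, and $\nabla f$ is unbounded by Proposition \ref{local}(1). The scaling \eqref{scaling} adjusts the mass to $M$.
\end{proof}

\section{Analysis of the singularity}\label{S5}

\begin{proof}[Proof of Theorem \ref{second}]
Let $\alpha\leq N-1$ and $q>N/(N-\alpha)$. Then $\phi_0\in L^{q'}_{loc}$ and the supports stay bounded. So $\|\phi_0*\rho\|_{L^\infty}$ is controlled by $\|\rho\|_{L^q}$, and the latter by $\|f\|_{L^q}$. By Proposition \ref{local}(1), neither norm is bounded on $[0,T^*)$. By Proposition \ref{local}(2), $\rho_\varepsilon(t)\to\rho(t)$ in $L^q$ for each $t<T^*$. This proves the first part.

The second part is invariant under \eqref{scaling}, so we may consider the solution before that rescaling. Let $\alpha<N-1$, and fix $k\geq n_0$. On $[0,T_k]$, conditions (P2), (B1), (B2) and (D) bound the field $a$ of each generation $n\leq k$, uniformly in $K$. By (D), the later generations add at most $\Theta_k^{-1}\sum_{n>k}(n+2)e^{-\alpha n/2}$. By Proposition \ref{local}(2), $\phi_0*\rho$ is therefore bounded on $[0,\min\{T_k,T^*\})$. Proposition \ref{local}(1) then gives $T^*>T_k$.

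Since $k$ is arbitrary, $T^*=T_\infty$. Letting $K\to\infty$ in \eqref{big}, we find
$$(\phi_0*\rho)(t,0)\geq1/\Theta_n\qquad\text{for }T_n\leq t<T^*.$$
Both assertions follow, because $\Theta_n\to0$ and $T^*-T_n\geq n\Theta_n$.
\end{proof}

\begin{rem}
Taking $L$ large in \eqref{scaling} gives blow-up from data that are arbitrarily small in any given $C^k$ norm, with large support. Taking $L$ small gives blow-up from arbitrarily small mass, with the solution confined to an arbitrarily small ball. Consequently, smooth solutions also blow up for every influence function that equals a positive multiple of $|x|^{-2\lambda}$ near the origin, whatever its tail, and on the torus.
\end{rem}

\begin{rem}
For $N-1<2\lambda<N$ we obtain blow-up of the gradient, but we do not prove that the density becomes unbounded. The argument does not apply when $N=1$, where there is no nonzero trace-free matrix. Nor does it cover the velocity diffusion included in \cite{PS}, which would act on the later generations while they wait. We make no claim about the stability of the blow-up.
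\end{rem}

\appendix
\section{Local theory for the singular kinetic model}\label{App}

We prove Proposition \ref{local} by the standard argument; compare \cite{CCH,CJ}. Constants may now depend on $\mu$, on the data and on a bound for the time interval.

For a smooth influence function the solution is global and smooth \cite{HT}, and friction only adds a linear term. If the velocities in the support are at most $U$, then $|b|\leq Ua$. So the maximal speed does not increase, and the support stays in a ball that is independent of the kernel. Write the equation as
$$\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=N(\mu+a)f.$$
On that ball $\|a\|_{C^k}+\|b\|_{C^k}\leq C\|f\|_{C^k}$, where $C$ depends only on a local $L^1$ norm of the kernel. Differentiating the equation and interpolating, we obtain
$$\frac d{dt}\|f\|_{C^k}\leq C_k\big(1+\|f\|_{C^1}\big)\|f\|_{C^k},\qquad k\geq1.$$
Applied with the kernels $\phi_\varepsilon$, this gives a local smooth solution of \eqref{CS} by compactness. It also shows that the solution can be continued as long as $\nabla f$ is bounded.

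Let $\alpha\leq N-1$, and suppose that $T^*<\infty$ and $\int_0^{T^*}\|a\|_{L^\infty}\,dt<\infty$. Then $f$ is bounded, by integration along characteristics. Splitting the convolutions at the radius $(e+\|\nabla f\|_{L^\infty})^{-1}$ gives
$$\|a\|_{C^1}+\|b\|_{C^1}\leq C\log\big(e+\|\nabla f\|_{L^\infty}\big).$$
Hence $\mathcal N=e+\|\nabla f\|_{L^\infty}$ satisfies $\dot{\mathcal N}\leq C\mathcal N\log\mathcal N$. So $\mathcal N$ stays bounded, which is a contradiction.

Finally, let $f_k$ be as in part (2), with field $a_k$ and force $F_k$. The difference $e_k=f_k-f$ solves
$$\partial_te_k+v\cdot\nabla_xe_k+F_k\cdot\nabla_ve_k=N(\mu+a_k)e_k-(F_k-F)\cdot\nabla_vf+N(a_k-a)f.$$
On the common support, $|F_k-F|+|a_k-a|\leq C\|e_k\|_{L^\infty}+o(1)$. On $[0,T']$ we therefore have
$$\frac d{dt}\|e_k\|_{L^\infty}\leq C\big(1+\|e_k\|_{L^\infty}\big)\|e_k\|_{L^\infty}+o(1),$$
and so $e_k\to0$ uniformly. The same estimate, applied to two solutions of \eqref{CS}, proves uniqueness.\qed

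\end{document}
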